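# Validity of perturbation theory for non-abelian lattice sigma models in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nearest-neighbor sigma models on $\mathbb Z^d$, $d\ge2$, whose spins take values in an orbit of a compact group. The class contains (1) the $O(N)$ model, (2) the principal chiral model, and (3) the $\mathbb{CP}^{N-1}$ model. We prove that the low-temperature expansion of every invariant local observable is asymptotic to all orders, in every translation-invariant Gibbs state. Its coefficients are the infinite-volume limits of those computed on finite tori. The main case is $d=2$. There the result was known for the abelian XY model, and it has been disputed for non-abelian models since the work of Patrascioiu and Seiler.

The proof adapts the *coupling renormalization* method that Yang and Yin developed for random block Schrödinger operators. A Ward identity and a sum zero property make every vertex smaller than its naive size. This gives an expansion of arbitrarily high order with an infrared cutoff. We then show that the remaining divergences cancel, without computing any diagram, by comparing the expansion with a quantity that does not depend on the cutoff.

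## 1. Introduction

The $O(N)$ model is the basic lattice system with a continuous symmetry. Its spins $S_x$ lie on the unit sphere of $\mathbb R^N$, and neighbors interact through the energy $\frac12|S_x-S_y|^2$. At large inverse temperature $\beta$, expanding around a constant configuration gives a formal series in $1/\beta$. In two dimensions, this series underlies the prediction that the non-abelian models, $N\ge3$, are asymptotically free [Po]. Its starting point, however, is questionable: there is no ordered state in two dimensions, and individual Feynman diagrams diverge in infinite volume.

On the formal side, Elitzur [El] conjectured that the divergences cancel in invariant observables. David [Da] showed this order by order for the continuum model, with a magnetic field as regulator. Hasenfratz [Ha] set up the expansion on a finite torus, where one lets the torus grow after computing each coefficient. This procedure takes $\beta\to\infty$ before the volume, whereas a Gibbs state is defined by the opposite order of limits. In one dimension the two orders give different answers for $N\ge3$.

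Patrascioiu and Seiler [PS] found boundary conditions in two dimensions whose limiting coefficients differ from the periodic ones. They argued that the standard series is not the asymptotic expansion of the infinite-volume model. Niedermayer, Niedermaier and Weisz [NNW] gave arguments, but no proof, for the opposite conclusion.

Rigorous results are much more limited. Bricmont, Fontaine, Lebowitz, Lieb and Spencer [BFLLS] proved that the series is asymptotic for $N=2$. Giuliani and Ott [GO] proved this for all $N$ when $d\ge3$. In two dimensions, Kupiainen [Ku] justified the $1/N$ expansion at fixed temperature, and Aru, Garban and Sepúlveda [AGS] identified the leading Gaussian behavior at low temperature. A recent preprint [OA] announces the exact asymptotics of the mass in the two-dimensional $O(4)$ model. That is a different quantity, and we use nothing from that work.

In this paper we prove that the standard series is asymptotic to all orders. To our knowledge, this is the first such theorem for a non-abelian model in two dimensions. The proof applies to all dimensions $d\ge2$ and to a general class of compact homogeneous targets.

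### 1.1. The model

**Definition 1.1 (Lattice sigma models).** Fix $d\ge2$, a closed connected subgroup $\mathsf G\subset SO(m)$, and a unit vector $o\in\mathbb R^m$. Let $\mathbb M=\mathsf Go$ have dimension $q\ge1$, and let $dS$ be its invariant probability measure. For spins $S_x\in\mathbb M$, set
$$H=\frac12\sum_{\{x,y\}:\,x\sim y}|S_x-S_y|^2 .$$
On the torus $\mathbb T_\ell=(\mathbb Z/\ell\mathbb Z)^d$, with $\ell\ge4$ even, let $\mu_{\ell,\beta}\propto e^{-\beta H}\prod_xdS_x$. Let $\mathscr G_\beta$ be the set of translation-invariant Gibbs (DLR) states on $\mathbb Z^d$. It contains every limit point of $\mu_{\ell,\beta}$ as $\ell\to\infty$.

The three standard examples are the following.

1. **$O(N)$ model.** $\mathbb M=\mathbb S^{N-1}$ and $\mathsf G=SO(N)$.
2. **Principal chiral model.** $\mathbb M=N^{-1/2}SU(N)\subset\mathbb C^{N\times N}$, with $SU(N)\times SU(N)$ acting on the two sides.
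3. **$\mathbb{CP}^{N-1}$ model.** $\mathbb M$ is the set of rank-one orthogonal projections on $\mathbb C^N$, with $SU(N)$ acting by conjugation.

An *invariant observable* is a function $O=P(S_{x_1},\dots,S_{x_j})$, where $P\in C^\infty(\mathbb M^j)$ is invariant under the diagonal action of $\mathsf G$. Its *range* is $r=3+\operatorname{diam}\{x_1,\dots,x_j\}$. The main example is $O=S_0\cdot S_x$.

### 1.2. Overview of the main results

We prove the following.

- **Asymptotic expansion** (Theorem 2.1). Each invariant observable has an asymptotic series in $1/\beta$, the same for all states in $\mathscr G_\beta$. The series remains valid when $r$ is any fixed power of $\beta$.
- **Exchange of limits** (Theorem 2.2). The torus coefficients converge, and their limits are the coefficients of this series.
- **Free energy** (Corollary 2.3). The free energy has an asymptotic expansion to all orders.

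We use the following notation. Constants $C$ may depend on the model, on $P$, on the order $n$ of the expansion, and on fixed exponents $p,\varepsilon$. They never depend on $\beta$, the state, or a length scale, unless we say so.

Distances on the lattice are graph distances. An oriented edge is $e=(x,y)$, its reversal is $\bar e$, and $\nabla f(e)=f_y-f_x$. The symbol $\sum_e$ means half the sum over oriented edges. We also regard an edge as the set of its two endpoints. For a finite set $B$, we write
$$\mathsf d(B)=1+\operatorname{diam}B,\qquad \langle e-w\rangle=\mathsf d(e\cup\{w\}),\qquad\langle e-e'\rangle=\mathsf d(e\cup e').$$

### 1.3. Coupling renormalization

Our approach comes from the work of Yang and Yin [YY]. Their resolvent expansion produces vertices whose naive size is too large for the expansion to close. They show that the coefficients of each vertex add up to almost zero, and that their self-energies have a similar sum zero property. They do not evaluate these sums. Instead, they observe that the sums do not depend on the size of the system. They then expand to finite order and tune the parameters as powers of one another, so that a nonzero sum would contradict Ward's identity.

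We meet two difficulties of the same kind. Write $g=\beta^{-1/2}$, and cut off the propagator at a length $L$.

The first difficulty is power divergences. A vertex can act as a mass term, and each such insertion costs $g^2L^2$. The naive expansion therefore stops at $L\approx\beta^{1/2}$, while an all-order result requires arbitrarily large powers of $\beta$. The Ward identity for local rotations writes each vertex as the divergence of a current, which saves one power of $L$. The current vanishes on constant configurations, and this sum zero property saves the other power. In our setting the property follows from a lattice reflection, and we arrange the expansion so that it persists at every order.

The second difficulty is that the resulting coefficients $c_k(L)$ are only bounded by powers of $\log L$. Here we use the comparison argument of [YY]. The number $c_k(L)$ does not depend on $\beta$, while the expectation of $O$ does not depend on $L$. At $g\approx L^{-1/n}$, an appreciable difference between $c_k(L)$ and $c_k(2L)$ would exceed the error of the order-$n$ expansion. Hence the logarithms must cancel.

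Several other ingredients are borrowed. Combining integration by parts with the infrared bound goes back to [BFLLS] and is also the basis of [GO]. The representation (4.1) below is an approximate Stein kernel. Subtracting the value on constant configurations, in a norm weighted by the diameter, is a familiar renormalization group device. Our passage from tori to all translation-invariant states follows an idea of Biskup and Kotecký [BK].

**Organization of the paper.** Section 2 states the results and Section 3 collects preliminaries. Section 4 defines our main tool, the gradient expansion, and states its consequence at a fixed cutoff. Section 5 deduces the main results. Sections 6 and 7 prove the two statements of Section 4. Two auxiliary lemmas are proved in the appendices.

## 2. Main results

**Theorem 2.1 (Asymptotic expansion).** *Consider a model in Definition 1.1, and let $O$ be an invariant observable of range $r$. There are real numbers $a_0(O),a_1(O),\dots$ such that, for every $n\ge1$ and $\varepsilon>0$,*
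$$\Big|\mu(O)-\sum_{k<n}a_k(O)\beta^{-k}\Big|\le Cr^{\varepsilon}\beta^{-n}\qquad\text{for all }\beta\ge1,\ \mu\in\mathscr G_\beta. \tag{2.1}$$
*The constant $C$ does not depend on the points $x_1,\dots,x_j$.*

We next identify the coefficients. On a fixed torus, $H$ vanishes exactly on the constant configurations, and its Hessian is nondegenerate in the transverse directions. Laplace's method therefore gives an asymptotic series
$$\mu_{\ell,\beta}(O)\sim\sum_{k\ge0}a_k^{(\ell)}(O)\beta^{-k}\qquad(\beta\to\infty). \tag{2.2}$$
This is standard perturbation theory with periodic boundary conditions.

**Theorem 2.2 (Exchange of limits).** *For every invariant observable $O$, every $n\ge1$ and every $\varepsilon>0$, there is $C=C(O,n,\varepsilon)$ such that for all even $\ell\ge C$ and all $\beta\ge1$,*
$$\Big|\mu_{\ell,\beta}(O)-\sum_{k<n}a^{(\ell)}_k(O)\beta^{-k}\Big|\le C(\log\ell)^C\beta^{-n}, \tag{2.3}$$
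$$\max_{k<n}|a_k^{(\ell)}(O)-a_k(O)|\le C\ell^{-1+\varepsilon}. \tag{2.4}$$

The bound (2.4) proves the form of Elitzur's conjecture in which the regulator is a periodic box. Together with Theorem 2.1, it settles the question raised in [PS] in favor of the standard series.

**Corollary 2.3 (Free energy).** *Let $\mathsf p(\beta)=\lim_{\ell\to\infty}\ell^{-d}\log\int e^{-\beta H}\prod_xdS_x$. There are numbers $\mathsf p_k$ such that, for every $n\ge1$, as $\beta\to\infty$,*
$$\mathsf p(\beta)=-\frac q2\log\beta+\sum_{k<n}\mathsf p_k\beta^{-k}+\mathrm O(\beta^{-n}).$$

*Proof.* Let $O=\frac14\sum_{y\sim0}|S_y-S_0|^2$. The function $\mathsf p$ is convex. Wherever it is differentiable, $-\mathsf p'(\beta)=\lim_\ell\mu_{\ell,\beta}(O)=\mu(O)$ for some $\mu\in\mathscr G_\beta$. Laplace's method gives $a_0^{(\ell)}=0$ and $a_1^{(\ell)}=\frac q2(1-\ell^{-d})$. Hence $a_0=0$ and $a_1=q/2$ by (2.4). Integrating (2.1) in $\beta$ gives the claim. ∎

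**Remark 2.4.** The theorems make no claim about convergence of the series, about distances exponentially large in $\beta$, or about states that are not translation invariant.

## 3. Preliminaries

Throughout, we set
$$g=\beta^{-1/2}\in(0,1],\qquad\psi_x=(S_x-o)/g\in\mathbb R^m .$$
Choose orthonormal coordinates whose first $q$ basis vectors $\tau_1,\dots,\tau_q$ span the tangent space $T_o\mathbb M$. Fix antisymmetric matrices $A_a$ in the Lie algebra of $\mathsf G$ with $A_ao=\tau_a$. The index $a$ always runs over $1,\dots,q$, and the index $i$ over $1,\dots,m$.

We treat two settings in parallel.

- **(C) Cutoff.** The lattice is $\mathbb Z^d$, $L\ge3$ is an integer, $\eta=1/L$, and $\mu\in\mathscr G_\beta$ is $\mathsf G$-invariant.
- **(P) Periodic.** The lattice is $\mathbb T_\ell$, $L=\ell$, $\eta=0$, and $\mu=\mu_{\ell,\beta}$.

### 3.1. Deterministic estimates

The following lemma provides the propagator. It is proved in Appendix A.

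**Lemma 3.1.** *In either setting there are even functions $K$ and $\chi$, supported in $\{|x|\le CL\}$, with $-\Delta K=\mathbf 1_0-\chi$ and the following properties. For $e=(x,y)$ and $e'=(x',y')$, put*
$$K(e,w)=K(y-w)-K(x-w),\qquad\Gamma(e,e')=K(e,y')-K(e,x').$$
*Then*
$$|K(e,w)|\le C\langle e-w\rangle^{1-d},\qquad|\Gamma(e,e')|\le C\langle e-e'\rangle^{-d},\qquad\sum_w|\chi(y-w)-\chi(x-w)|\le C\eta. \tag{3.1}$$

Summation by parts gives
$$\nabla\psi(e)=\sum_{e'}\Gamma(e,e')\nabla\psi(e')+\nabla(\chi*\psi)(e). \tag{3.2}$$

We also need two elementary sums. A geodesic $\gamma$ has at most $2s+1$ vertices in any ball of radius $s$. Using this for the first bound, we have, uniformly in $w$,
$$\sum_{e'\in\gamma}\langle e'-w\rangle^{-1}\le C\log(2+|\gamma|),\qquad\sum_{e':\,\langle e-e'\rangle\le CL}\langle e'-w\rangle^{-d}\le C\log L. \tag{3.3}$$

### 3.2. A priori bound and Ward identity

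The next lemma is the only place where reflection positivity enters. It is proved in Appendix B.

**Lemma 3.2.** *For $\mu=\mu_{\ell,\beta}$ or $\mu\in\mathscr G_\beta$, and for every $p<\infty$,*
$$\|S_x-S_0\|_{L^p(\mu)}\le C_p\,g\sqrt{\log(2+|x|)} .$$

Since $\mu$ is $\mathsf G$-invariant, the spins have no preferred direction. We select one by weighting a single site:
$$\vartheta=e^{-|\psi_0|^2/2},\qquad d\nu=\vartheta\,d\mu/\mu(\vartheta).$$
If $F$ is an invariant function, averaging over global rotations gives $\mu(Ff(S_0))=\mu(F)\int f\,dS$ for every bounded $f$. This has three consequences.

First, $\nu(F)=\mu(F)$ for every invariant $F$.

Second, the law of $S_0$ under $\nu$ is proportional to $\vartheta\,dS$. By Laplace's method at $o$, every monomial $\mathbf m$ in the coordinates of $\psi_0$ satisfies
$$\nu(\mathbf m)=\sum_{k<n}\kappa_k(\mathbf m)g^k+\mathrm O(g^n), \tag{3.4}$$
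where $\kappa_k(\mathbf m)$ depends only on $\mathbb M$, $o$ and $\mathbf m$.

Third, Lemma 3.2 applies to the invariant function $|S_x-S_0|$ under $\nu$. Hence
$$\|\psi_x\|_{L^p(\nu)}\le C_p\sqrt{\log(2+|x|)}. \tag{3.5}$$

Let $X_w^a$ be $g$ times the generator of the rotation $S_w\mapsto e^{tA_a}S_w$. In the variables $\psi$,
$$X^a_w=(\tau_a+gA_a\psi_w)\cdot\partial/\partial\psi_w .$$
Put $\xi_w^a=\beta X^a_wH$. For a finitely supported family $T=(T^a_w)$ of smooth local functions, define
$$\delta(T)=\sum_{a,w}\big(T^a_w\xi^a_w-X^a_wT^a_w\big).$$

**Lemma 3.3 (Ward identity).** *For $e=(x,y)$, let $N^a(e)=(A_a\psi_x)\cdot\psi_y$. For every finitely supported $f$ and every smooth local function $Y$,*
$$\sum_wf(w)\xi^a_w=\sum_e\nabla f(e)\big(\nabla\psi^a(e)+gN^a(e)\big), \tag{3.6}$$
$$Y\delta(T)=\delta(YT)+\sum_{a,w}T^a_wX^a_wY, \tag{3.7}$$
$$\nu(\delta(T))=-\sum_a\nu(\psi^a_0T^a_0). \tag{3.8}$$

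*Proof.* Up to a constant, the edge $e=(x,y)$ contributes $-S_x\cdot S_y$ to $H$. Since $A_a$ is antisymmetric, $\sum_wf(w)X^a_w$ maps this term to $g\nabla f(e)\,(A_aS_x)\cdot S_y$. Substituting $S=o+g\psi$ gives
$$(A_aS_x)\cdot S_y=g\nabla\psi^a(e)+g^2N^a(e).$$
This proves (3.6). The identity (3.7) is the Leibniz rule.

Rotations preserve $dS$, so the DLR equation at $w$ gives $\mu(X^a_wY)=\mu(Y\xi^a_w)$. Thus $\mu(\delta(T))=0$ for every $T$. Now apply (3.7) with $Y=\vartheta$, and note that $X_w^a\vartheta=-\mathbf 1_{w=0}\,\psi^a_0\vartheta$. This gives (3.8). ∎

### 3.3. Polynomials, norms and the sum zero property

We work with formal polynomials in the independent variables $g$ and $\psi^i_x$. Their coefficients never depend on $\beta$ or $\mu$. The constraint $S_x\in\mathbb M$ is imposed only when a polynomial is evaluated.

Write $F=\sum c_{k,\mathbf m}g^k\mathbf m$, where $\mathbf m$ runs over monomials in $\psi$. For a finite nonempty set $B$, define
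$$|F|_1=\sum|c_{k,\mathbf m}|,\qquad\|F\|_B=\sum|c_{k,\mathbf m}|\,\mathsf d(B\cup\operatorname{supp}\mathbf m).$$
If two sets intersect, then $\mathsf d$ of their union is at most the sum of their values of $\mathsf d$. Also, $|F|_1\le\|F\|_{e'\cup\{w\}}/\langle e'-w\rangle$. These two facts give
$$\|F\|_{B\cup\{w\}}\le\Big(1+\frac{\mathsf d(B\cup e')}{\langle e'-w\rangle}\Big)\|F\|_{e'\cup\{w\}}. \tag{3.9}$$

Each polynomial or random variable below is *based* at the origin or at an edge. A polynomial is *admissible* if its degree is at most $C$ and it involves only sites within distance $CL$ of its base.

For numbers, $u\preccurlyeq v$ means $|u|\le C(\log L)^Cv$. For a random variable $U$ based at $z$, the notation $U\preccurlyeq v$, or $U=\mathrm O_\preccurlyeq(v)$, means
$$\|U\|_{L^p(\nu)}\le C_p\big(\log(L+|z|)\big)^Cv\qquad\text{for every }p<\infty .$$
By (3.5) and Hölder's inequality, every admissible polynomial satisfies
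$$F\preccurlyeq|F|_1. \tag{3.10}$$

Let $F^\flat(v)$ be the polynomial in $g$ and $v\in\mathbb R^m$ obtained by setting every $\psi_x$ equal to $v$. Let $\mathcal S$ be the group of lattice maps $z\mapsto u\pm z$. It acts on polynomials by $\psi_z\mapsto\psi_{\sigma z}$. A *one-form* is a family of polynomials $t(e)$ such that
$$t(\bar e)=-t(e),\qquad t(\sigma e)=\sigma t(e)\quad(\sigma\in\mathcal S).$$
For example, $N^a$ is a one-form.

**Lemma 3.4 (Sum zero property).** *Every one-form satisfies $t(e)^\flat=0$.*

*Proof.* For $e=(x,y)$, the map $\sigma z=x+y-z$ sends $e$ to $\bar e$. Hence $\sigma t(e)=-t(e)$. Relabeling sites does not change $F^\flat$, so $t(e)^\flat=-t(e)^\flat$. ∎

## 4. Gradient expansion

For a Gaussian free field, integration by parts removes a factor $\nabla\psi(e)$ and differentiates the other factors. Our main tool is an approximate version of this rule for the interacting measure.

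**Definition 4.1 (Kernel).** A *kernel* is a family $T(e)=(T^a_w(e))_{a,w}$ of admissible polynomials based at $e$ with the following properties:

- $T^a_w(e)=0$ when $\langle e-w\rangle>CL$;
- $T^a_{\sigma w}(\sigma e)=\sigma T^a_w(e)$ for all $\sigma\in\mathcal S$;
- $\sup_{e,w,a}\|T^a_w(e)\|_{e\cup\{w\}}\preccurlyeq1$.

**Definition 4.2 (Gradient expansion).** Put $\epsilon_n=g^n+\eta$. A *gradient expansion of order $n$* consists of kernels $T^{(1)},\dots,T^{(m)}$, whose terms of order $g^0$ do not depend on $\psi$, such that
$$\nabla\psi^i(e)=\delta(T^{(i)}(e))+\rho^i(e),\qquad\rho^i(e)\preccurlyeq\epsilon_n. \tag{4.1}$$

**Theorem 4.3 (Construction of the gradient expansion).** *In both settings, a gradient expansion of order $n$ exists for every $n\ge0$.*

No smallness of $g$ is assumed here. We will deduce the following expansion for observables.

**Proposition 4.4 (Expansion at a fixed cutoff).** *Let $O$ be an invariant observable of range $r\le L$, and fix $n\ge1$. In either setting there are numbers $c_0,\dots,c_{n-1}$, independent of $\beta$ and $\mu$, such that $c_k\preccurlyeq r$ and*
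$$\Big|\mu(O)-\sum_{k<n}c_kg^k\Big|\le Cr(\log L)^C(g^n+\eta)\qquad\text{for all }g\in(0,1]. \tag{4.2}$$
*Moreover, there is a constant $C_*$ such that (4.2), with the coefficients and the value of $\eta$ from setting (C), also holds for $\mu_{\ell,\beta}$ whenever $\ell\ge C_*L$.*

We denote the coefficients by $c_k(L)$ in setting (C), and by $c_k^{(\ell)}$ in setting (P).

## 5. Proof of the main results

In this section we assume Proposition 4.4. We repeatedly use the following consequence of the equivalence of norms on polynomials of degree less than $n$:
$$\sup_{0<g\le g_0}\Big|\sum_{k<n}u_kg^k\Big|\le M\quad\Longrightarrow\quad|u_k|\le C_nMg_0^{-k}. \tag{5.1}$$

Averaging a state in $\mathscr G_\beta$ over $\mathsf G$ gives a $\mathsf G$-invariant state in $\mathscr G_\beta$ with the same value of $\mu(O)$. Therefore (4.2), in setting (C), holds for every $\mu\in\mathscr G_\beta$.

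**Proposition 5.1 (Cancellation of infrared divergences).** *Fix $n$. For $k<n$, the limit $b_k=\lim_{L\to\infty}c_k(L)$ exists. Moreover, $|b_k|\le Cr^2$ and*
$$|c_k(L)-b_k|\le Cr(\log L)^CL^{-1+k/n}\qquad(L\ge r). \tag{5.2}$$

*Proof.* Let $r\le L\le L'\le2L$. For each $g$, choose any $\mu\in\mathscr G_\beta$ and apply (4.2) with both cutoffs. The unknown quantity $\mu(O)$ cancels on subtraction, and we obtain
$$\Big|\sum_{k<n}\big(c_k(L)-c_k(L')\big)g^k\Big|\le Cr(\log L)^C(g^n+L^{-1}).$$
The coefficients on the left do not depend on $g$. Applying (5.1) with $g_0=L^{-1/n}$ gives
$$|c_k(L)-c_k(L')|\le Cr(\log L)^CL^{-1+k/n}.$$
Since $k<n$, these bounds are summable over dyadic scales. This proves convergence and (5.2). Taking $L=r$ and using $c_k(r)\preccurlyeq r$ gives $|b_k|\le Cr^2$. ∎

*Proof of Theorems 2.1 and 2.2.*

**Step 1: an expansion in $g$.** Take $L=\lceil\max(r,g^{-n})\rceil$. Then $L^{-1+k/n}g^k\le g^n$ for $k<n$. Hence (4.2) and (5.2) give
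$$\Big|\mu(O)-\sum_{k<n}b_kg^k\Big|\le Cr\big(\log(r+\beta)\big)^Cg^n\qquad(\mu\in\mathscr G_\beta).$$
The right side is $o(g^{n-1})$ as $g\to0$. By uniqueness of asymptotic expansions, $b_k$ does not depend on $n$. Applying the last bound at order $n+1$ and using $|b_n|\le Cr^2$, we get
$$\Big|\mu(O)-\sum_{k<n}b_kg^k\Big|\le Cr^2g^n\qquad\text{for every }n. \tag{5.3}$$

**Step 2: dependence on the range.** Fix $n$ and $\varepsilon$. Choose $n'>n$ with $2n/n'\le\varepsilon$, and put $g_0=r^{-2/n'}$.

Since $|\mu(O)|\le\sup|P|$, the bound (5.3) at order $n'$ shows that $\sum_{k<n'}b_kg^k$ is bounded by $C$ on $(0,g_0]$. By (5.1), $|b_k|\le Cg_0^{-k}$ for $k<n'$.

If $g\le g_0$, we use (5.3) at order $n'$. The remainder at order $n$ is then at most $C\sum_{k=n}^{n'}(g/g_0)^k$. If $g>g_0$, we bound each term separately, and the remainder is at most $C\sum_{k<n}(g/g_0)^k$. In both cases,
$$\Big|\mu(O)-\sum_{k<n}b_kg^k\Big|\le C(g/g_0)^n\le Cr^\varepsilon g^n. \tag{5.4}$$

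**Step 3: comparison with the torus.** In this step constants may depend on $r$. In setting (P) we have $\eta=0$. Comparing (4.2) with (2.2) at fixed $\ell$ shows that
$$c^{(\ell)}_{2k}=a_k^{(\ell)},\qquad c^{(\ell)}_{2k+1}=0 .$$
Thus (4.2) at order $2n$ is (2.3).

Next take $L=\lfloor\ell/C_*\rfloor$. Both versions of (4.2) apply to $\mu_{\ell,\beta}$, so
$$\Big|\sum_{k<n}\big(c_k^{(\ell)}-c_k(L)\big)g^k\Big|\le C(\log\ell)^C(g^n+\ell^{-1}).$$
Using (5.1) with $g_0=\ell^{-1/n}$, and then (5.2), we find
$$|c_k^{(\ell)}-b_k|\le C(\log\ell)^C\ell^{-1+k/n}.$$
Neither $c_k^{(\ell)}$ nor $b_k$ depends on $n$. We may therefore take $n$ large and obtain the bound $C\ell^{-1+\varepsilon}$. In particular, $b_k=0$ for odd $k$.

Set $a_k(O)=b_{2k}$. Then (2.4) follows, and (5.4) at order $2n$ is (2.1). ∎

## 6. Construction of the gradient expansion

We prove Theorem 4.3 by induction on $n$. In Sections 6.1 and 6.2, a gradient expansion of order $n$ is assumed to be given.

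### 6.1. One contraction

Let the base $B_0$ be either $\{0\}$ or an edge. Consider a monomial $\mathbf m=\psi^{i_1}_{y_1}\cdots\psi^{i_h}_{y_h}$ and a site $x\in B_0$. Telescoping gives
$$\mathbf m-\mathbf m^\flat(\psi_x)=\sum_{s=1}^hY_s\,(\psi^{i_s}_{y_s}-\psi^{i_s}_x),\qquad Y_s=\prod_{u<s}\psi^{i_u}_x\prod_{u>s}\psi^{i_u}_{y_u}. \tag{6.1}$$
Let $\gamma_s$ be a geodesic oriented from $x$ to $y_s$, and put
$$\Theta_s=\sum_{e'\in\gamma_s}T^{(i_s)}(e').$$
Let $\operatorname{Av}$ denote the uniform average over $x\in B_0$, over the orderings of the factors of $\mathbf m$, and over the geodesics. Define
$$\mathcal U\mathbf m=\operatorname{Av}\sum_sY_s\Theta_s,\qquad \mathcal C\mathbf m=\operatorname{Av}\sum_{s,a,w}(\Theta_s)^a_w\,X^a_wY_s,\qquad \mathcal R\mathbf m=\operatorname{Av}\sum_sY_s\sum_{e'\in\gamma_s}\rho^{i_s}(e').$$
Extend these maps linearly over polynomials in $g$. Because all choices are averaged, $\mathcal U$ and $\mathcal C$ commute with the action of $\mathcal S$, provided the base is moved as well.

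**Lemma 6.1.** *Let $F$ be an admissible polynomial based at $B_0$. Then*
$$F=\operatorname{Av}F^\flat(\psi_x)+\delta(\mathcal UF)+\mathcal CF+\mathcal RF. \tag{6.2}$$
*The polynomials $(\mathcal UF)^a_w$ and $\mathcal CF$ are admissible, and $(\mathcal UF)^a_w=0$ unless $w$ is within distance $CL$ of $B_0$. Moreover,*
$$\sup_{a,w}\|(\mathcal UF)^a_w\|_{B_0\cup\{w\}}+\|\mathcal CF\|_{B_0}\preccurlyeq\|F\|_{B_0},\qquad\mathcal RF\preccurlyeq\epsilon_n\|F\|_{B_0}. \tag{6.3}$$

*Proof.* In (6.1), write each difference as a sum of gradients along $\gamma_s$. Insert (4.1) and apply (3.7). This proves (6.2). The statements about degrees and supports follow directly from the definitions.

For (6.3), it suffices to take $F=\mathbf m$. Put $B=B_0\cup\operatorname{supp}\mathbf m$, so that $\|\mathbf m\|_{B_0}=\mathsf d(B)$. The path $\gamma_s$ has at most $\mathsf d(B)$ edges, and each of them satisfies $\mathsf d(B\cup e')\le2\mathsf d(B)$. By Definition 4.1, (3.9) and (3.3),
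$$\|(\Theta_s)^a_w\|_{B\cup\{w\}}\preccurlyeq\sum_{e'\in\gamma_s}\Big(1+\frac{\mathsf d(B)}{\langle e'-w\rangle}\Big)\preccurlyeq\mathsf d(B), \tag{6.4}$$
uniformly in $w$. Since $Y_s$ is supported in $B$, this gives the bound on $\mathcal U\mathbf m$.

The polynomial $X^a_wY_s$ is supported in $B$ and satisfies $|X^a_wY_s|_1\le C$. It vanishes unless $w\in\operatorname{supp}Y_s$. Thus only boundedly many $w$ contribute to $\mathcal C\mathbf m$, and all of them lie in $B$. So (6.4) also gives the bound on $\mathcal C\mathbf m$.

Finally, each of the at most $C\mathsf d(B)$ terms $Y_s\rho^{i_s}(e')$ is $\mathrm O_\preccurlyeq(\epsilon_n)$, by (3.10) and Hölder's inequality. ∎

### 6.2. Expansion of one-forms

**Lemma 6.2.** *Let $t$ be an admissible one-form with $\sup_e\|t(e)\|_e\preccurlyeq1$. Then there is a kernel $T[t]$ such that*
$$t(e)=\delta(T[t](e))+\mathrm O_\preccurlyeq(\epsilon_n).$$

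*Proof.* Apply Lemma 6.1 to $t(e)$ with base $e$. The first term in (6.2) vanishes by Lemma 3.4. Hence
$$t(e)=\delta(\mathcal Ut(e))+\mathcal Ct(e)+\mathrm O_\preccurlyeq(\epsilon_n), \tag{6.5}$$
and $\mathcal Ut$ is a kernel by (6.3).

The family $\mathcal Ct$ is again a one-form. Indeed, it is covariant because $\mathcal C$ commutes with $\mathcal S$. It changes sign under $e\mapsto\bar e$ because $\mathcal C$ is linear and the two orientations have the same base. By (6.3), $\mathcal Ct$ satisfies the hypotheses of the lemma, so we can iterate (6.5).

The iteration terminates. At order $g^0$, the polynomials $\Theta_s$ are constants and $X^a_w$ is a partial derivative. So, modulo $g$, the map $\mathcal C$ lowers the degree in $\psi$ by two and annihilates polynomials of degree at most one. After boundedly many steps, the result is divisible by $g$, and its degree is still bounded.

Repeating this argument $n$ times gives a constant $s_0$, independent of $L$, such that $\mathcal C^{s_0}t$ is divisible by $g^n$. By (6.3) and (3.10), $\mathcal C^{s_0}t(e)\preccurlyeq g^n$. We may take $T[t]=\sum_{s<s_0}\mathcal U\mathcal C^st$. ∎

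### 6.3. Proof of Theorem 4.3

For $n=0$, take $T^{(i)}=0$. Then (4.1) follows from (3.5). We now construct an expansion of order $n+1$ from one of order $n$.

**Tangential components.** Fix $a\le q$. By (3.1) and (3.5), the last term in (3.2) is $\mathrm O_\preccurlyeq(\eta)$. Applying (3.6) with $f(w)=K(e,w)$ to the first term, we obtain
$$\nabla\psi^a(e)=\sum_wK(e,w)\xi^a_w-g\sum_{e'}\Gamma(e,e')N^a(e')+\mathrm O_\preccurlyeq(\eta). \tag{6.6}$$

The first sum equals $\delta(\mathcal K(e))$, where $\mathcal K^b_w(e)=\mathbf 1_{a=b}K(e,w)$. This family is covariant because $K$ is even. It is a kernel because
$$|K(e,w)|\,\langle e-w\rangle\le C\langle e-w\rangle^{2-d}\le C .$$
This bound fails for $d=1$.

For the second sum, apply Lemma 6.2 to $N^a$, and set
$$\widetilde T(e)=\sum_{e'}\Gamma(e,e')\,T[N^a](e').$$
This family is covariant, admissible, and of range at most $CL$. By (3.9) with $B=e$, followed by (3.1) and (3.3),
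$$\|\widetilde T^b_w(e)\|_{e\cup\{w\}}\preccurlyeq\sum_{e':\,\langle e-e'\rangle\le CL}\Big(\frac1{\langle e-e'\rangle^{d}}+\frac1{\langle e-e'\rangle^{d-1}\langle e'-w\rangle}\Big)\preccurlyeq1 .$$
In the last step we used $u^{1-d}v^{-1}\le u^{-d}+v^{-d}$. Thus $\widetilde T$ is a kernel.

Since $\sum_{e'}|\Gamma(e,e')|\preccurlyeq1$, equation (6.6) becomes
$$\nabla\psi^a(e)=\delta\big(\mathcal K(e)-g\widetilde T(e)\big)+\mathrm O_\preccurlyeq(g\epsilon_n+\eta).$$

**Normal components.** Fix $i>q$. Near $o$, the manifold $\mathbb M$ is the graph over $T_o\mathbb M$ of a smooth map that vanishes to second order. Hence there is a polynomial $Q_i$, with no constant or linear term, such that
$$|(S-o)^i-Q_i(S-o)|\le C|S-o|^{n+2}.$$
By compactness, this bound holds on all of $\mathbb M$ after increasing $C$.

Let $\Phi_i(\psi)=g^{-2}Q_i(g\psi)$, which is a polynomial in $g$ and $\psi$. For $e=(x,y)$, define the one-form $t_i(e)=\Phi_i(\psi_y)-\Phi_i(\psi_x)$. By (3.5) and Lemma 6.2,
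$$\nabla\psi^i(e)=g\,t_i(e)+\mathrm O_\preccurlyeq(g^{n+1})=\delta\big(g\,T[t_i](e)\big)+\mathrm O_\preccurlyeq(g\epsilon_n+g^{n+1}).$$

In both cases the error is $\mathrm O_\preccurlyeq(\epsilon_{n+1})$, and the terms of order $g^0$ in the new kernel are constants. This completes the induction. ∎

## 7. Expansion at a fixed cutoff

*Proof of Proposition 4.4.* By translation invariance, we may assume $x_1=0$. Extend $P$ to a smooth compactly supported function on $(\mathbb R^m)^j$. Taylor's formula at $(o,\dots,o)$ and (3.5) give
$$O=F+\mathrm O_\preccurlyeq(g^n),\qquad\|F\|_{\{0\}}\le Cr,$$
where $F$ is an admissible polynomial. Since $O$ is invariant,
$$\mu(O)=\nu(O)=\nu(F)+\mathrm O_\preccurlyeq(g^n).$$

Fix a gradient expansion of order $n$, and use the maps of Section 6.1 with base $\{0\}$. Define
$$\mathcal DF=\mathcal CF-\sum_a\psi^a_0\,(\mathcal UF)^a_0 .$$
For every admissible $F$, Lemma 6.1 and (3.8) give
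$$\nu(F)=\nu\big(F^\flat(\psi_0)\big)+\nu(\mathcal DF)+\mathrm O_\preccurlyeq\big(\epsilon_n\|F\|_{\{0\}}\big),\qquad\|\mathcal DF\|_{\{0\}}\preccurlyeq\|F\|_{\{0\}}. \tag{7.1}$$

To see that the iteration of (7.1) terminates, count the factors of a monomial $\mathbf m$ that sit at sites other than $0$. The $s$-th term in (6.1) vanishes if $y_s=0$. Otherwise, $Y_s$ has strictly fewer such factors than $\mathbf m$. Modulo $g$, the map $\mathcal D$ only differentiates $Y_s$ or multiplies it by coordinates of $\psi_0$. So, modulo $g$, it strictly lowers this count, and it annihilates monomials whose count is zero.

As in Lemma 6.2, there is therefore a constant $s_0$ such that $\mathcal D^{s_0}F$ is divisible by $g^n$. Iterating (7.1) and using (3.10), we get
$$\mu(O)=\nu(F_*(\psi_0))+\mathrm O_\preccurlyeq(r\epsilon_n),\qquad F_*=\sum_{s<s_0}(\mathcal D^sF)^\flat .$$

The polynomial $F_*$ has bounded degree and satisfies $|F_*|_1\preccurlyeq r$. Its coefficients do not depend on $\beta$ or $\mu$. Insert (3.4) for each of its monomials, and move all powers $g^k$ with $k\ge n$ into the error. This proves (4.2) and the bound $c_k\preccurlyeq r$.

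For the last assertion, consider the argument in setting (C), including the bounds on those errors $\rho^i(e)$ that it uses. Apart from placing $x_1$ at the origin, it uses $\mu$ only through $\mathsf G$-invariance and Lemmas 3.2 and 3.3. These are applied to functions of the spins within distance $CL$ of the origin. If $\ell\ge C_*L$ with $C_*$ large, this ball and its neighboring sites embed in $\mathbb T_\ell$, where $\mu_{\ell,\beta}$ has the same properties. Hence the same identities and estimates hold for $\mu_{\ell,\beta}$, with the same coefficients. ∎

## Appendix A. Proof of the deterministic estimates

*Proof of Lemma 3.1.* Consider setting (C). Let $G$ be the standard even solution of $-\Delta G=\mathbf 1_0$ on $\mathbb Z^d$. It is a multiple of the Green function for $d\ge3$, and of the potential kernel for $d=2$. The classical difference estimates [LL, Chapter 4] are
$$|\nabla^kG(x)|\le C(1+|x|)^{2-d-k},\qquad k=1,2 .$$
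Let $\zeta$ be a smooth even function that equals $1$ on the Euclidean unit ball and is supported in the ball of radius $2$. Put
$$\zeta_x=\zeta(x/L),\qquad c=G(L,0,\dots,0),\qquad K(x)=\zeta_x\,(G(x)-c).$$
For $|x|\asymp L$, summing the gradient bound along a path gives $|G(x)-c|\le CL^{2-d}$. The first two bounds in (3.1) now follow from the product rule. Moreover,
$$\chi(x)=(G(x)-c)\Delta\zeta_x+\sum_{y\sim x}(\zeta_y-\zeta_x)(G(y)-G(x)).$$
This function is supported where $|x|\asymp L$, and its gradient is at most $CL^{-d-1}$. This gives the third bound.

In setting (P), take $\chi=\ell^{-d}$ and $K=\int_0^\infty(p_t^{(\ell)}-\ell^{-d})\,dt$, where $p_t^{(\ell)}$ is the heat kernel on the torus. The third bound is trivial. For $t\le\ell^2$, periodizing the standard estimate on $\mathbb Z^d$ gives
$$|\nabla^kp^{(\ell)}_t(x)|\le C(1+t)^{-(d+k)/2}\Big(1+\frac{|x|^2}{1+t}\Big)^{-d-1}.$$
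For $t\ge\ell^2$, the Fourier series gives $|\nabla^kp_t^{(\ell)}|\le C\ell^{-d-k}e^{-t/(C\ell^2)}$. Integrating in $t$ with $k=1,2$ proves the first two bounds. ∎

## Appendix B. Proof of the a priori bound

We use Gaussian domination in the following form [FSS]. On an even torus, for any compactly supported single-spin measure on $\mathbb R^m$, and for any antisymmetric $\mathbb R^m$-valued function $h$ on edges,
$$\mu_{\ell,\beta}\Big(\exp\sum_eh(e)\cdot\nabla\psi(e)\Big)\le\exp\Big(\frac12\sum_e|h(e)|^2\Big). \tag{B.1}$$

*Proof of Lemma 3.2.* Fix $x\ne0$, and let $B$ be the cube of radius $2|x|$ centered at $0$. Inside $B$ there is a unit flow $\theta$ from $0$ to $x$ with
$$\sum_e\theta(e)^2\le R:=C\log(2+|x|).$$
Indeed, $0$ can be joined to $x$ by boundedly many single edges and diagonals of planar squares. The effective resistance between opposite corners of an $s\times s$ grid is $\mathrm O(\log s)$ [LP, Chapter 9]. The flow satisfies $\sum_e\theta(e)\nabla\psi(e)=\psi_x-\psi_0$.

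On a torus, choose a shortest representative of $x$ and project $\theta$. This increases the energy of the flow by at most a constant factor. Then (B.1) shows that each coordinate of $\psi_x-\psi_0$ is sub-Gaussian with variance at most $CR$. This proves the lemma for $\mu_{\ell,\beta}$.

Now let $\mu\in\mathscr G_\beta$. Fix a coordinate $i$, a sign, and $t>0$. Put
$$E_z=\{\pm(\psi^i_{z+x}-\psi^i_z)>t\},\qquad\lambda=t^2/(4R).$$
Let $Q$ be a cube of side $s$, tiled by the translates $B+z$ with $z\in Z$. Embed $Q$ in an even torus of side $\ell>s+2$.

The translated flows have disjoint supports. For $Z'\subset Z$, apply (B.1) to their sum over $Z'$, multiplied by $\pm t/R$ in coordinate $i$. Markov's inequality then gives
$$\mu_{\ell,\beta}\Big(\bigcap_{z\in Z'}E_z\Big)\le e^{-2\lambda|Z'|}.$$
Expanding $\prod_z\big(1+(e^\lambda-1)\mathbf 1_{E_z}\big)$, we obtain
$$\mu_{\ell,\beta}\Big(\exp\Big(\lambda\sum_{z\in Z}\mathbf 1_{E_z}\Big)\Big)\le(1+e^{-\lambda})^{|Z|}.$$

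The marginals of $\mu$ and $\mu_{\ell,\beta}$ on $Q$ are both mixtures of finite-volume Gibbs measures with boundary conditions. The interaction is bounded, so their densities differ by a factor of at most $e^{C\beta s^{d-1}}$. Jensen's inequality and translation invariance now give
$$\lambda|Z|\,\mu(E_0)\le\log\mu\Big(\exp\Big(\lambda\sum_{z\in Z}\mathbf 1_{E_z}\Big)\Big)\le C\beta s^{d-1}+|Z|e^{-\lambda}.$$
Divide by $|Z|=s^d/|B|$ and let $s\to\infty$. This gives $\mu(E_0)\le\lambda^{-1}e^{-\lambda}$. Integrating this tail bound yields $\|\psi_x-\psi_0\|_{L^p(\mu)}\le C_p\sqrt R$, as claimed. ∎
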